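\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbf E}\renewcommand{\P}{\mathbf P}
\newcommand{\I}{\mathbf I}
\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cF}{\mathcal F}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\mes}{mes}\DeclareMathOperator{\cov}{cov}

\title{The sharp logarithmic factor in the CLT for quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S_N$ be the normalized sum of $N$ independent copies of a centred vector $X\in\R^d$, $d\ge4$, with covariance $\C$ and $\beta=\E|\C^{-1/2}X|^4<\infty$. Let $\Delta_N$ be the Kolmogorov distance between a quadratic form $\Q[S_N]$ and its Gaussian limit, and let $\theta_1\ge\theta_2\ge\cdots$ be the moduli of the eigenvalues of $\C\Q$. We prove that
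\[
\Delta_N\le c(d,\theta_1/\theta_4)\,\frac\beta N\,
\log\Bigl(2+\min\Bigl\{\frac N\beta,\ \frac{\theta_1^2}{\theta_5^2}\,\frac\beta N\Bigr\}\Bigr),
\]
and that the logarithmic factor has the right order in $N$, $\beta$ and $\theta_5$ simultaneously. Thus the optimal rate for the class of nondegenerate forms in dimension four is $N^{-1}\log N$, which answers a question of G\"otze and Zaitsev (2014). For $d\ge5$, their rate $\beta/N$ holds with a constant free of $\theta_5,\dots,\theta_d$ as soon as $\theta_5\ge\theta_1\sqrt{\beta/N}$. The bound extends to shifted forms and to summands that are not identically distributed.
\end{abstract}

\section{Introduction}

Let $X,X_1,X_2,\dots$ be i.i.d.\ vectors in $\R^d$ with mean zero and invertible covariance matrix $\C$, and let $G\sim N(0,\C)$. For a symmetric matrix $\Q$ write $\Q[x]=\langle\Q x,x\rangle$. Put
\begin{gather*}
S_N=N^{-1/2}(X_1+\dots+X_N),\qquad \beta=\E|\C^{-1/2}X|^4,\\
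\Delta_N=\sup_x\bigl|\P\{\Q[S_N]\le x\}-\P\{\Q[G]\le x\}\bigr|.
\end{gather*}
Denote by $\theta_1\ge\dots\ge\theta_d$ the moduli of the eigenvalues of $\C\Q$, and set $\theta_j=0$ for $j>d$.

G\"otze and Zaitsev (2014) [below GZ] proved that
\begin{equation}\label{GZ}
\Delta_N\le c_d\,(\operatorname{tr}\C)^{d/2}(\det\C)^{-1/2}\beta/N\qquad\text{if } 5\le d<\infty\text{ and }\Q^2=I.
\end{equation}
They left the rate in dimensions $2$, $3$ and $4$ as an open question. We settle dimension four for the class of all nondegenerate forms. We also determine how small $\theta_5$ must be before it affects the rate.

\begin{theorem}\label{T1}
If $d\ge4$ and $0<\theta_1\le K\theta_4$, then
$\Delta_N\le c(d,K)\,\dfrac\beta N\log\Bigl(2+\dfrac N\beta\Bigr)$.
\end{theorem}

\begin{theorem}\label{T2}
If in addition $\theta_5\ge\theta_1\sqrt{\beta/N}$, then $\Delta_N\le c(d,K)\,\beta/N$.
\end{theorem}

Both statements are special cases of our main result, Theorem~\ref{main}. By Theorem~\ref{lower}, the logarithm in the first and the threshold in the second have the best possible order. For comparison, the constant in \eqref{GZ} is at least $c_d\prod_{j\le d}(\theta_1/\theta_j)^{1/2}$.

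The subject goes back to Esseen (1945), whose bound $O(N^{-d/(d+1)})$ for ellipsoids gives $N^{-4/5}$ in dimension four. G\"otze (1979) introduced symmetrization for quadratic forms, and Bentkus and G\"otze (1997) reached the rate $N^{-1}$ for $d\ge9$. The extension to $d\ge5$ in GZ rests on the lattice point methods of G\"otze (2004) and of G\"otze and Margulis; see Buterus, G\"otze, Hille and Margulis (2022). Recently Naumov, Samsonov, Spokoiny and Ulyanov (2026) obtained a bound of order $N^{-1}$ for centred balls and non-identically distributed summands, with the effective rank in place of the dimension. Their assumptions force $\theta_6$ to be comparable with $\theta_1$.

Logarithms in four variables are familiar in number theory. The lattice remainder of the centred ball of radius $r$ in $\R^4$ is $O(r^2\log r)$, and even $O(r^2\log^{2/3}r)$ by a theorem of Walfisz, but it is not $O(r^2)$; see Ivi\'c et al.\ (2004). For signature $(2,2)$, Eskin, Margulis and Mozes (1998) [below EMM] bounded the number of lattice points of norm at most $r$ in a fixed shell by $O(r^2\log r)$.

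We now outline the proof. With $r^2\asymp N/\beta$, one has to bound an integral of $\varphi(t)/t$ over $1/r\le|t|\le1$, where $\varphi$ is the characteristic function of $r^2\Q[S_N]$. In dimension four the integral of $|\varphi(t)/t|$ can be as large as $r^{-2}\log^2r$, so cancellation is needed. Our main tool is an inverse theorem, Lemma~\ref{inverse}. It shows that the second logarithm can arise only if many summands lie very close to a lattice on which $\Q$ is almost a multiple of an integer form. For integer forms the circle method applies. There the sum over the numerators of the Farey fractions turns out to be an average of sawtooth series, and these are bounded.

Several ingredients come from earlier work. The reduction to random signs follows Bentkus and G\"otze, and the passage to lattices by H\"older's inequality follows GZ. Lemma~\ref{nondiv} is a variant of the height function estimates of EMM, Benoist and Quint (2012) and Khalil (2020). Our covering arguments are in the manner of Dani and Margulis (1993), Kleinbock and Margulis (1998) and Lindenstrauss et al.\ (2019). The idea of passing a critical exponent by excluding nearly rational forms appears, for other group actions, in Eskin, Margulis and Mozes (2005) and Kim (2024).

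\section{Results}

From now on $X_1,\dots,X_N$ are independent and centred, but need not be identically distributed. Assume that $\C=\cov S_N$ is invertible, and put
\[
\xi_j=N^{-1/2}\C^{-1/2}X_j,\qquad \vt=\theta_5/\theta_1 .
\]
Let $p$ be the density of $G$. For $a\in\R^d$ define the Edgeworth correction and the corresponding error by
\begin{gather*}
E_a(x)=-\frac1{6N^{3/2}}\sum_j\int_{\Q[y-a]\le x}\E\,p'''(y)X_j^3\,dy,\\
\Delta_N^{(a)}=\sup_x\bigl|\P\{\Q[S_N-a]\le x\}-\P\{\Q[G-a]\le x\}-E_a(x)\bigr|.
\end{gather*}
Since $p'''$ is odd, $E_0=0$ and $\Delta_N^{(0)}=\Delta_N$.

\begin{theorem}\label{main}
Let $4\le d<\infty$ and $0<\theta_1\le K\theta_4$. If $\sum_j\E\min\{|\xi_j|^3,|\xi_j|^4\}\le\Lambda<\infty$, then
\[
\Delta_N^{(a)}\le c(d,K)\bigl(1+|\C^{-1/2}a|^3\bigr)\,\Lambda\,
\log\bigl(2+\min\{\Lambda^{-1},\Lambda\vt^{-2}\}\bigr).
\]
\end{theorem}

In the i.i.d.\ case one may take $\Lambda=\beta/N$, which gives Theorems~\ref{T1} and~\ref{T2}. The least admissible $\Lambda$ is then equivalent to the sum $\Pi_3+\Lambda_4$ of truncated moments in Theorem~2.2 of GZ.

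\begin{theorem}\label{lower}
Let $d\ge4$, $\beta\ge d(d+1)$ and $0\le\vt\le1$, with $\vt=0$ if $d=4$. There are a symmetric vector $X$ with $\C=I$, $\E|X|^4=\beta$ and a form with $\theta_1=\theta_4=1$, $\theta_5=\vt$ such that, for i.i.d.\ copies of $X$,
\[
\Delta_N\ge c_d\,\frac\beta N\log\mathcal R
\qquad\text{whenever}\quad
\mathcal R:=\min\Bigl\{\frac N\beta,\frac{\beta}{N\vt^2}\Bigr\}\ge\frac1{c_d}.
\]
Here $c_d>0$ depends on $d$ only.
\end{theorem}

The form in Theorem~\ref{lower} is indefinite, and we do not claim that the logarithm is optimal for ellipsoids. We do not compute the dependence on $d$ and $K$, and we measure the shift in a stronger norm than GZ. In these respects Theorem~\ref{main} does not contain their bound.

\medskip\noindent\textbf{Notation.}
We write $e(x)=\exp(2\pi ix)$, $\|\cdot\|$ for the operator norm and $\mes$ for Lebesgue measure. Implied constants, and the words ``small'' and ``large'', may depend on $d$, $K$ and the implied constants in the hypotheses. The exponents $c,C>0$ are absolute and may change from line to line. A square matrix $M$ is \emph{regular} if $\|M\|+\|M^{-1}\|\ll1$.

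In Sections 4--8, $r$ is a large parameter, $T_1$ is the point of $[1/r,1]$ nearest to $1/(\vt r^2)\in(0,\infty]$, and
\[
L=\log(3T_1r).
\]
Fix a smooth even function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $1/r\le T\le1$ put $\omega_T(t)=\chi(t/T)-\chi(rt)$ and
\[
\cI_T(\varphi)=\sup_x\Bigl|\int\varphi(t)e(-tx)\omega_T(t)\frac{dt}t\Bigr|,
\qquad \int_{(T)}f=\int_{T\le|t|\le2T}f(t)\frac{dt}{|t|}.
\]
For $T'\le T$ the function $\omega_T-\omega_{T'}$ is supported in $T'\le|t|\le2T$, and $\omega_{1/r}=0$. We cover such ranges by dyadic \emph{blocks} $T\le|t|\le2T$. There are $O(L)$ blocks between $1/r$ and $2T_1$.

\section{Proof of the lower bound}

Put $s=\beta/d-d+1\ge2$ and $r^2=N/s$. Let $X$ have independent coordinates, equal to $\pm\sqrt s$ with probability $1/(2s)$ each and to $0$ otherwise. Take
\[
\Q[x]=2x_1x_2-2x_3x_4+\vt(x_5^2+\dots+x_d^2).
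\]
The coordinates of $Z=rS_N$ are integers with variance $r^2$, and $\phi(t)=\E e(tZ_1)\ge0$. We have $\E e(t\Q[Z]/2)=g(t)^2g_1(t)$, where $g(t)=\E\phi(tZ_2)\ge0$ and $|g_1(t)-1|\ll|t|\vt r^2$.

Choose $T\le1/4$ with $T\asymp\min\{1,1/(\vt r^2)\}$ so that $\operatorname{Re}g_1\ge1/2$ on $[0,3T]$. Then $R=Tr\asymp\sqrt{\mathcal R}$ is large. Let $\psi\ge0$ be smooth, supported in $[1/2,3]$ and equal to $1$ on $[3/4,5/2]$. Its Fourier transform has bounded variation, and $|\E e(t\Q[rG]/2)|\ll(tr^2)^{-2}$. Hence
\begin{equation}\label{low1}
\frac1T\int\psi(t/T)g(t)^2\,dt\ll\Delta_N+r^{-2}.
\end{equation}

Let $u(x)=(1-|x|/2r)_+$. Since $\widehat u\ge0$ and $\phi\ge0$, all the numbers $\E\,u(Z_2)e(jZ_2/q)$ are nonnegative. Averaging over $j$ modulo $q$ gives
\[
\P\{q\mid Z_2,\ |Z_2|\le2r\}\ge q^{-1}\E\,u(Z_2)\ge1/(2q).
\]
On this event $\phi(tZ_2)\ge1/2$ if $|t-a/q|\le1/(20r^2)$. Thus $g(t)\ge1/(4q)$ on these intervals, which are disjoint for reduced fractions with $q\le r$. For $1\le a\le R$ the interval $[a/2T,a/T]$ contains $\gg\Phi(a)/T$ integers $q$ coprime to $a$, where $\Phi$ is Euler's function. So the left side of \eqref{low1} is
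\[
\gg r^{-2}\sum_{a\le R}\Phi(a)a^{-2}\gg r^{-2}\log R .
\]
This proves Theorem~\ref{lower}.\qed

\section{Proof of Theorem \ref{main}}

After a linear change of variables and a scaling, $\C=I$ and $\Q$ is diagonal with entries of moduli $1=\theta_1\ge\dots\ge\theta_d$. Let $e_1,\dots,e_d$ be the standard basis. A vector has \emph{type} $i$ if it lies within $1/10$ of $e_i$. The following lemma is proved in Section~8.

\begin{lemma}\label{signs}
Let $Y=\sum\epsilon_jz_j$, where the $\epsilon_j$ are independent and uniform on $\{\pm1/2\}$, and the fixed vectors $z_j$ consist of $r^2$ vectors of each type $i\le\min\{d,5\}$. Put $\varphi_b(t)=\E e(t\Q[Y+b])$ and $A_b=1+|b|/r$. Then
\[
\int_{-1}^1|\varphi_b|\,dt\ll\frac L{r^2},\qquad
\int_{|t|\le2/r}|\nabla_b^3\varphi_b|\frac{dt}{|t|}\ll\frac{A_b^3}{r^2},\qquad
\cI_1(\varphi_b)\ll\frac{A_b^2L}{r^2}.
\]
\end{lemma}

\emph{Smoothing.} Let $\kappa$ be a real Schwartz function on $\R^d$ such that $\kappa^*(s)=\int e^{i\langle s,y\rangle}\kappa(y)\,dy$ equals $1$ near $0$ and vanishes for $|s|\ge1$. We claim that $\Psi_b(x)=\P\{\Q[Y+b]\le x\}$ satisfies
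\begin{equation}\label{smooth}
\sup_x\Bigl|\Psi_b(x)-\int\Psi_{b+y}(x)\kappa(y)\,dy\Bigr|\ll A_b^3Lr^{-2}.
\end{equation}
Esseen's inequality bounds the increments of $\Psi_b$ over unit intervals by $O(\int_{-1}^1|\varphi_b|\,dt)$; see Petrov (1975), Chapter~3. So replacing each $\Psi_{b+y}$ by $\Psi_{b+y}*\widehat\chi$ costs $O(Lr^{-2})$. The difference in \eqref{smooth} then becomes
\[
\frac i{2\pi}\int\Bigl(\varphi_b(t)-\int\varphi_{b+y}(t)\kappa(y)\,dy\Bigr)e(-tx)\bigl(\omega_1(t)+\chi(rt)\bigr)\frac{dt}t .
\]
For the part with $\omega_1$ we use the third bound of the lemma. The moments of $\kappa$ of orders one and two vanish, so Taylor's formula and the second bound handle the part with $\chi(rt)$. This proves \eqref{smooth}.

\emph{Truncation.} We have $\sum\E|\xi_j|^3\le\Lambda+\sqrt{d\Lambda}$. Hence $\Delta_N^{(a)}\ll1+\Lambda$, and we may assume that $\Lambda$ is small. Put $\xi_j'=\xi_j\I\{|\xi_j|\le1\}$, $\eta_j=\xi_j'-\E\xi_j'$ and $S'=\sum\xi_j'$. Then $\P\{S'\ne S_N\}\le\Lambda$. The cumulants of $S'$ of orders $1,2,3$ differ from those of $S_N$ by $O(\Lambda)$, and $\sum\E|\eta_j|^k\ll_k\Lambda$ for $k\ge4$.

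\emph{Extraction of signs.} Let $\gamma>0$ be small and $m=\lfloor\gamma/\Lambda\rfloor$. Distribute the vectors $\sqrt m\,\eta_j$ independently and uniformly among $m$ groups, and let $W$ be the sum of one group. Averaged over the partition, both $\|\cov W-I\|^2$ and the sum of the fourth moments in the group are $O(m\Lambda)=O(\gamma)$. Fix a partition for which these bounds hold in at least half of the groups.

If $\gamma$ is small enough, Lyapunov's theorem gives a number $p_0\gg1$ such that each of these sums $W$ falls into each ball of radius $1/20$ about $\pm e_i/2$ with probability at least $p_0$. Thus the law of $W$ is a mixture which contains, for each $i\le\min\{d,5\}$, a component of weight $2p_0$ of the form
\[
\tfrac12(x^++x^-)+\epsilon(x^+-x^-).
\]
Here $x^+-x^-$ has type $i$, and the sign $\epsilon=\pm1/2$ is independent of $x^\pm$.

Put $r^2=\lfloor p_0m/2\rfloor\asymp1/\Lambda$. By Chebyshev's inequality each type occurs at least $r^2$ times, except with probability $O(\Lambda)$. Keep $r^2$ signs of each type and condition on everything else. Then $\sqrt m(S'-a)=Y+b$, with $Y$ as in Lemma~\ref{signs}. Jensen's inequality and $\E|S'|^3\ll1$ give $\E A_b^3\ll1+|a|^3$. By \eqref{smooth}, we may replace the law of $S'$ by its convolution $\mu$ with $m^{d/2}\kappa(\sqrt m\,\cdot)$ at the cost $O((1+|a|^3)L\Lambda)$. Note that $L\asymp\log(2+\min\{\Lambda^{-1},\Lambda\vt^{-2}\})$.

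\emph{The smoothed law.} It remains to show that $\mu$ is within $O(\Lambda)$ in total variation of the Edgeworth measure. The latter has the transform
\[
f_0(s)=e^{-|s|^2/2}(1+P(s)),\qquad P(s)=\tfrac16\sum\E(i\langle s,\xi_j\rangle)^3 .
\]
Let $f$ and $f_j$, $j\ge1$, be the characteristic functions of $S'$ and $\eta_j$, in the normalization of $\kappa^*$. We consider derivatives of orders up to $d+1$.

For $|s|\le\Lambda^{-1/8}$ all $f_j$ are close to $1$, because $\E|\eta_j|^2\ll\sqrt\Lambda$. Taylor's formula shows that $\log f(s)+|s|^2/2-P(s)$ and its derivatives are $O(\Lambda(1+|s|)^4)$. The coefficients of $P$ are $O(\sqrt\Lambda)$.

For $\Lambda^{-1/8}\le|s|\le\sqrt m$ we use $|f_j(s)|^2\le1-\E\langle s,\eta_j\rangle^2+|s|^4\E|\eta_j|^4$. It bounds the product of all but a bounded number of the $|f_j|$ by $e^{-|s|^2/4}$. Moreover $\sum_j|\partial^\alpha f_j|\ll1+|s|$ for $\alpha\ne0$, so the Leibniz rule bounds the derivatives of $f$.

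Together these estimates give, on all of $\R^d$,
\[
\bigl|\partial^\alpha\bigl(f(s)\kappa^*(s/\sqrt m)-f_0(s)\bigr)\bigr|\ll\Lambda e^{-|s|^2/8},\qquad|\alpha|\le d+1 .
\]
Hence the two densities differ by $O(\Lambda(1+|x|)^{-d-1})$, and the theorem follows.\qed

\section{Some facts on lattices}

Consider a Euclidean norm on $\R^k$ in which $\Z^k$ has covolume one. For a rational subspace $V$ of dimension $l$, let $|V|$ be the covolume of $V\cap\Z^k$. It is the norm of the primitive vector $v\in\bigwedge^l\Z^k$ representing $V$. Put $|\{0\}|=1$ and $\alpha=\max_V|V|^{-1}$. We use three standard facts; see Cassels (1959) and EMM. The unit ball contains $O(\alpha)$ integer points. Dilating a symmetric convex body by $\rho\ge1$ multiplies the number of its integer points by $O(\rho^k)$. Finally,
\begin{equation}\label{sub}
|V\cap V'|\,|V+V'|\le|V|\,|V'|.
\end{equation}
We also use the Remez inequality: a real polynomial of degree at most $k$ satisfies $|p|\le\delta\max_I|p|$ on a proportion at most $4\delta^{1/k}$ of an interval $I$, unless $p=0$.

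\begin{lemma}\label{cover}
Let $p_j\ge0$ be finitely many polynomials of degree at most $k$ with $\max_Ip_j\ge1$, and let $\Omega=\{u\in I:\min_jp_j(u)\le1\}$. Suppose that at each point of $E\subset I$ some $p_j$ is at most $\delta\le1$, and at most $n$ of the $p_j$ are at most $1$. Then $\mes E\le8n\delta^{1/k}\mes\Omega$.
\end{lemma}

\begin{proof}
For each $j$ take the components of $\{u\in I:p_j\le1\}$ that meet $E$, and mark a point of $E$ in each. The maximum of $p_j$ on such a component is $1$, so $p_j\le\delta$ on a proportion at most $4\delta^{1/k}$ of it. Among the components containing a given point $x$, those marked on one side of $x$ all contain the nearest of their marks. Hence at most $2n$ components contain $x$.
\end{proof}

Fix a regular $4\times4$ matrix $A$ with $|\det A|=1$. For $z=u+iy$, $y>0$, and $n,m\in\R^4$ put
\[
g_z(n,m)=\bigl(y^{1/2}n,\ y^{-1/2}(A^{-1}m-un)\bigr),\qquad|x|_z=|g_zx|,
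\]
and define $|V|_z$ and $\alpha(z)$ accordingly. The maps $g_zg_i^{-1}$ belong to $\mathrm{SL}_2(\R)$ acting on $\R^2\otimes\R^4$.

Let $v$ lie in an exterior power of $\R^8$, or of the matrix space $M_8(\R)$, on which $g_z$ acts by conjugation. Split $g_iv$ into its invariant part and its nontrivial irreducible components, and realize the latter in spaces of polynomials. This gives $v=v^0+v^+$ and
\begin{equation}\label{poly}
|v|_z^2=|v^0|^2+|v^+|_z^2,\qquad
|v^+|_{u+iy}\asymp\sum_jy^{-k_j/2}\max_{|\zeta|\le y}|P_j(u+\zeta)| .
\end{equation}
Here $|v^0|$ does not depend on $z$, $k_j\ge1$ and $\deg P_j\le k_j$. In $\bigwedge^l\R^8$ we have $k_j\le l^*:=\min\{l,8-l\}$, with $k_j\in\{2,4\}$ for $l=4$, and $|v^+|_z^2$ is a polynomial in $u$ of degree at most $8$. By \eqref{poly},
\begin{equation}\label{top}
|v^+|_{u_0+i}\ll\max_{u\in I}|v^+|_{u+iy}\qquad(u_0\in I,\ \mes I\gg1,\ y\le1).
\end{equation}
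An integer shear $(n,m)\mapsto(n,m-B_0n)$ with $B_0=u_0A+O(1)$ makes $|\cdot|_{u_0+i}$ equivalent to the standard norm. In particular $\alpha(u_0+i)\ll1$, and $\alpha(u+iy)\ll y^{-2}$ for $y\le1$.

Call $z$ \emph{$D$-bounded} if $|V|_z\ge D^{-l^*}$ for all $l$ and all rational $V$ of dimension $l$.

\begin{lemma}\label{nondiv}
Let $1\le s<2$, $0<y\le1$, $D\ge1$, and let $I$ be an interval of length $\gg1$. The points $u\in I$ for which $u+iy$ is not $D$-bounded have measure $\ll_sD^{-s}\mes I$.
\end{lemma}

\begin{proof}
We may take $\mes I=1$. We shall choose a small $\delta$, then a large integer $J$, and then a small $\varepsilon$. For $V$ of dimension $0<l<8$ put
\[
\phi_V(z)=\bigl(\varepsilon^{l(8-l)}/|V|_z\bigr)^{s/l^*},\qquad
F=\max\{1,\max_V\phi_V\},\qquad m(y)=\int_IF(u+iy)\,du .
\]
If two distinct subspaces of the same dimension had $\phi_V\ge F/J^4$, then \eqref{sub} and the concavity of $l^*$ would give $\varepsilon^{-2}\le J^{32}$. We choose $\varepsilon$ so that this is impossible.

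Let $\mathcal V(z)=\{V:\phi_V(z)\ge F(z)/J^3\}$, a set of at most seven subspaces. Passing from $z=u+iy$ to $z'=u'+iy/J$ with $|u'-u|\le y$ changes each $\phi_V$ by a factor $O(J)$. Therefore $F(z')\le1+\sum_{V\in\mathcal V(z)}\phi_V(z')$.

If $\deg P\le k$, factorization gives points $x_1,\dots,x_k\in[-3,3]$ such that, for $|x|\le1$,
\[
\max_{|\zeta|\le1/J}|P(x+\zeta)|\gg\max_{[-1,1]}|P|\ \prod_{j\le k}(|x-x_j|+1/J).
\]
Apply this to the largest term in \eqref{poly} and use H\"older's inequality. Since $0<ks/l^*<2$, we obtain, with some $\gamma=\gamma(s)>0$,
\[
\frac1y\int_{|u'-u|\le y}|v^+|_{z'}^{-s/l^*}du'\ll J^{-\gamma}|v^+|_z^{-s/l^*}.
\]
Call $V$ \emph{flat} at $z$ if $|v^+|_z<\delta|v^0|$. The average of $\phi_V(z')$ is $\ll\phi_V(z)$ for flat $V$, and $\ll J^{-\gamma}\delta^{-2}\phi_V(z)$ otherwise.

To estimate the flat terms, fix $l$ and a dyadic number $\nu$, and consider the $V$ with $\nu\le|v^0|<2\nu$. If $\nu\gg1$, then $\phi_V\ll1$. If $\nu$ is small, \eqref{top} shows that $p_V(u)=\nu^{-2}|v^+|_{u+iy}^2$ exceeds $1$ somewhere on $I$. Wherever $p_V\le1$ we have $\phi_V\asymp\lambda_\nu:=(\varepsilon^{l(8-l)}/\nu)^{s/l^*}$. So Lemma~\ref{cover}, with $n=1$, applies to the set where such a $V$ is flat and belongs to $\mathcal V(u+iy)$. This set has measure $\ll\delta^{1/4}\mes\{u\in I:F\gg\lambda_\nu\}$. Multiply by $\lambda_\nu$ and sum over $\nu$ and $l$.

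For $y=J^{-k}$, a partition of $I$ into intervals of length $y$ now yields
\[
m(y/J)\ll1+(J^{-\gamma}\delta^{-2}+\delta^{1/4})\,m(y),
\]
with a constant independent of $\delta$, $J$ and $\varepsilon$. Thus $m(y/J)\le m(y)/2+O(1)$ for suitable $\delta$ and $J$. It follows that $m(y)\ll_s1$ for all $y\le1$. If $z$ is not $D$-bounded, then $F(z)\gg_sD^s$, and Markov's inequality finishes the proof.
\end{proof}

For a $4\times4$ matrix $M$ and $\eta>0$ define
\[
\cH(M,\eta)=\inf\bigl\{h\ge1:\ \|M-\varkappa B\|\le h\eta\text{ for some }\varkappa\in\R,\ B\in M_4(\Z),\ \|B\|\le h\bigr\}.
\]
The following consequence of the definition will be used twice.
\begin{itemize}
\item[(R)] Let $\|M\|\ll1$, $\cH(M,\eta)<h$, and let $h\eta$ be small. If $\mu$ is an entry of $M$ with $|\mu|\gg1$, then $M/\mu$ is within $O(h\eta)$ of a rational matrix with a common denominator at most $h$.
\end{itemize}

\begin{lemma}\label{inverse}
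Let $I=[U,2U]$, $U\gg1$, $0<y\le1$ and $\lambda\ge1$. Then
\[
\mes\{u\in I:\alpha(u+iy)\ge\lambda^2\}\ll U\lambda^{-1}\bigl(\lambda^{-c}+\cH(A,y/U)^{-c}\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is large and $\lambda\ll1/y$. Put $D=\lambda^{0.51}$ and $J=\lambda^{1/5}$. By Lemma~\ref{nondiv}, at any height at most $1$ the points that are not $D$-bounded have measure $O(U\lambda^{-1.01})$, and those with $\alpha\gg\mu^2$ have measure $O(U\mu^{-0.99})$. Let $E$ be the part of our set where $u+iy$ is $D$-bounded.

\emph{Step 1: windows.} For $u\in E$ there is a subspace $V$ with $|V|_{u+iy}\le\lambda^{-2}$, and it must have dimension four. By \eqref{sub}, distinct four-dimensional subspaces satisfy
\begin{equation}\label{unique}
|V|_z|V'|_z\ge D^{-6}=\lambda^{-3.06}\qquad\text{at $D$-bounded points }z.
\end{equation}
Divide $I$ into \emph{windows} of lengths between $Jy$ and $2Jy$. Within a window $|V|_{u+iy}$ changes by a factor $O(J^4)$, and $J^4\lambda^{-4}=\lambda^{-3.2}$. So all points of $E$ in a window share the same $V$.

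For each window meeting $E$ define a dyadic number $\Theta\gg1$, possibly infinite, by
\[
|v^+|_{u+iJy}\asymp J^2\lambda^{-2}\Theta^{-1}\quad\text{on the window}.
\]
Apply the Remez inequality to the largest term of \eqref{poly} at height $Jy$. The condition $|v^+|_{u+iy}\le\lambda^{-2}$ then confines $u$ to a proportion
\begin{equation}\label{prop}
\ll\max_{k=2,4}J^{-1/2}(\Theta/J^2)^{1/k}
\end{equation}
of the window. For $\Theta\le J^2$ this equals $\Theta^{1/4}/J$.

\emph{Step 2: large $\Theta$.} Recall that $|v^0|\le\lambda^{-2}$. For a given $\Theta\le J^2$ the windows lie in the set $\alpha(u+iJy)\gg\lambda^2\Theta/J^2$. By \eqref{prop} they contribute $O(U\lambda^{-0.99}\Theta^{-1/4})$ to $\mes E$. In the same way, the windows with $J^2<\Theta\le J^{5/2}$ together contribute $O(U\lambda^{-0.99}J^{-1/4})$.

For $\Theta>J^{5/2}$ consider $p_V=\lambda^4|v^+|^2_{u+iJy}$, where $\dim V=4$ and $|v^0|\le\lambda^{-2}$. By \eqref{top}, $\max_Ip_V\ge1$, while $p_V\ll1/J$ on a window belonging to $V$. By \eqref{unique}, Lemma~\ref{cover} applies with $n=1$ to the points where $u+iJy$ is $D$-bounded. It bounds their measure by $O(U\lambda^{-0.99}J^{-1/8})$.

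Altogether, the windows with $\Theta>\lambda^{0.08}$ contribute $O(U\lambda^{-1.01})$.

\emph{Step 3: separation.} Let $\Theta\le\lambda^{0.08}$, and let $u\in E$ lie in the window. If $\psi$ is the largest principal angle between $g_{u+iy}V$ and $\R^4\times\{0\}$, then
\[
J^2/\Theta\ll|V|_{u+iJy}/|V|_{u+iy}\le J^2(\cos^2\psi+J^{-2})^{1/2}.
\]
Hence $\cos\psi\gg1/\Theta$. This means that $V=\{(n,\Gamma n)\}$ for a rational matrix $\Gamma$ with
\begin{equation}\label{graph}
\Gamma=uA+O(\Theta y).
\end{equation}
Let $q$ be the index in $\Z^4$ of $\{n\in\Z^4:\Gamma n\in\Z^4\}$. Then $|V|_{u+iJy}\asymp q(Jy)^2$. Thus $q\asymp y_1^{-2}$, where $y_1\le1$ is a small constant multiple of $y\lambda\Theta^{1/2}$.

Fix $\Theta$. Keep at least half of its windows so that no two are adjacent, and pick a point of $E$ in each. For two of these points \eqref{graph} shows that $\Gamma-\Gamma'$ is invertible. Therefore
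\[
1\le|v\wedge v'|=qq'|\det(\Gamma-\Gamma')|\ll y_1^{-4}|u-u'|^4 .
\]
If the constant in $y_1$ is small, the points are $y_1$-separated. Write their number as $\delta_\Theta U/y_1$, so that $\delta_\Theta\ll1$. By \eqref{prop},
\begin{equation}\label{sumdelta}
\mes E\ll U\lambda^{-1}\Bigl(\lambda^{-0.01}+\sum_\Theta\delta_\Theta\Theta^{-1/4}\Bigr).
\end{equation}

We shall find absolute constants $c_1,C_1$ with the following property: if $h$ is large, $h\le\lambda^{c_1}$, and $\delta_\Theta\ge1/h$ for some $\Theta\le h^4$, then $\cH(A,y/U)\le h^{C_1}$. For $h=\min\{\lambda^{c_1},\cH(A,y/U)^{1/(2C_1)}\}$ the sum in \eqref{sumdelta} is then $O(1/h)$, which proves the lemma.

If $U/y_1\le h^C$, the property follows from \eqref{graph} with the integer matrix $B=q\Gamma$. So we may assume that $U/y_1$ exceeds a large fixed power of $h$.

\emph{Step 4: a common stabilizer.} Group consecutive points into triples. There are $\gg U/(hy_1)$ triples $u_1,u_2,u_3$ of diameter $O(hy_1)$. For such a triple put
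\[
\cF=\{F\in M_8(\R):FV_j\subset V_j,\ j=1,2,3\}.
\]
The $V_j$ are pairwise complementary, so this rational space has dimension $16$. Let $w\in\bigwedge^{16}M_8(\Z)$ be its primitive vector. We claim that
\begin{equation}\label{w}
|w|_z\le h^C,\qquad|w^+|_z\le h^C/\lambda\qquad\text{for }z=u+iy_1,\ |u-u_1|\le y_1/2 .
\end{equation}

Indeed, $g_zV_j$ is the graph of $s_jI+O(h^2/\lambda)$, where the numbers $s_j=(u_j-u)/y_1=O(h)$ are $1$-separated. In particular $|V_j|_z\ll h^4$. The norm $|w|_z$ equals the covolume of the annihilator of $\cF$ in the dual lattice. This annihilator is the direct sum of the spaces $V_j^\perp\otimes V_j$, whose covolumes are $|V_j|_z^8$. This proves the first bound.

A block matrix $\bigl(\begin{smallmatrix}F_1&F_2\\F_3&F_4\end{smallmatrix}\bigr)$ preserves the graph of $S$ exactly when
\begin{equation}\label{ricc}
F_3+F_4S-SF_1-SF_2S=0 .
\end{equation}
For a unit element of $g_z\cF g_z^{-1}$, interpolation at $s_1,s_2,s_3$ shows that $F_2$, $F_3$ and $F_4-F_1$ are $O(h^C/\lambda)$. So this element is within $O(h^C/\lambda)$ of an $\mathrm{SL}_2$-invariant matrix. Taking the exterior product of an orthonormal basis proves the second bound.

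At an $h^2$-bounded point all successive minima of $\Z^8$ lie between $h^{-C}$ and $h^C$. There the number of integer vectors $w$ with $|w|_z\le h^C+1$ is at most a fixed power of $h$. Apply Lemma~\ref{cover} to the polynomials $|w^+|^2_{u+iy_1}$ with $|w^0|\le h^C$ whose maximum on $I$ is at least $1$. Together with Lemma~\ref{nondiv}, it shows that the intervals in \eqref{w} belonging to such $w$ cover measure $\ll U(h^{-2}+h^C\lambda^{-c})$ in $I$. All the intervals together cover measure $\gg U/h$.

Hence, if $c_1$ is small, at least half of the triples have $\max_I|w^+|_{u+iy_1}<1$. By \eqref{top} they satisfy $|w|_{U+i}\le h^C$, and there are at most $h^C$ such vectors $w$. So one space $\cF$ is shared by at least $h^{-C}U/y_1$ triples. It therefore preserves the graphs of three matrices $\Gamma,\Gamma',\Gamma''$ whose points $u,u',u''$ are at mutual distances at least $h^{-C}U$.

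\emph{Step 5: rationality.} Apply the integer shear with $B_0=UA+O(1)$. It subtracts $B_0$ from the three matrices, and by Minkowski's theorem $\cF$ now has a basis of integer matrices of norm at most $h^C$. For an element of this basis substitute $S=xA-B_0$ into the left side of \eqref{ricc}. By \eqref{graph}, the resulting quadratic polynomial in $x$ is $O(h^CUy)$ at $x=u,u',u''$. Its leading coefficient $-AF_2A$ is thus $O(h^Cy/U)=O(h^C/\lambda)$. Since $F_2$ is integral, $F_2=0$.

Now \eqref{ricc} gives $F_4\Delta=\Delta F_1$ on $\cF$, where $\Delta=\Gamma-\Gamma'$ is invertible. So $F_1$ determines $F$, and since $\dim\cF=16$, every matrix $F_1$ occurs. The solutions $B$ of the linear system $F_4B=BF_1$, $F\in\cF$, are therefore the multiples of $\Delta$. By Cramer's rule there is an integer solution $B\ne0$ with $\|B\|\le h^C$. Finally, \eqref{graph} gives $A=\Delta/(u-u')+O(h^Cy/U)$. Thus $\cH(A,y/U)\le h^C$.
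\end{proof}

\section{Integrals of the counting function}

For a $k\times k$ matrix $M$ with $k\in\{4,5\}$ and $\|M\|\ll1$ put
\[
\cN_M(t)=\#\{(m,n)\in\Z^{2k}:|m|\le r,\ |tMm-n|\le1/r\}.
\]
By the dilation property,
\begin{equation}\label{tails}
\sum_{m,n\in\Z^k}\bigl(1+|m|/r+r|tMm-n|\bigr)^{-11}\ll\cN_M(t).
\end{equation}
If $k=4$, $M$ is regular and $|t|\le2/r$, then $n=O(1)$, and each $n$ confines $m$ to a ball of radius $O(1/(|t|r))$. Hence
\begin{equation}\label{smallt}
r^{-2}\cN_M(t)^{1/2}\ll\min\{1,(tr^2)^{-2}\},\qquad|t|\le2/r .
\end{equation}
In the rest of this section $1/r\le T\le1$, $R=Tr$ and $\eta=1/(Tr^2)$.

\begin{lemma}\label{four}
There is an absolute $c_0>0$ with the following property. Let $M$ be a regular $4\times4$ matrix and $\cH=\cH(M,\eta)$. Then $\cN_M\ll R^4$ on the block $T\le|t|\le2T$, and for $\lambda\ge1$
\begin{gather}
\int_{(T)}\lambda\,\I\{\cN_M\ge\lambda^2\}\ll\lambda^{-c_0}+\cH^{-c_0},\label{weak}\\
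\int_{(T)}\min\{\cN_M^{1/2},\lambda\}\ll1+\cH^{-c_0}\log(2\lambda),\qquad
\int_{(T)}\cN_M^{1/2}\ll1+\cH^{-c_0}\log(3R).\label{strong}
\end{gather}
\end{lemma}

\begin{proof}
We may take $t>0$. Put $\mu=|\det M|^{1/4}$, $A=\mu M^{-1}$, $u=1/(\mu t)$ and $y=R^{-2}$. The pairs counted by $\cN_M(t)$ satisfy $|n|\ll R$ and $|m-uAn|\ll1/R$. So $\cN_M(t)\ll\alpha(u+iy)\ll R^4$. Here $u\in[U,2U]$ with $U\asymp1/T$, and $y/U\asymp\eta$.

We have $\cH\ll\cH(A,y/U)^3$. To see this, replace an approximating integer matrix by its adjugate, or by $0$ if the error of approximation is not small. Now Lemma~\ref{inverse} gives \eqref{weak}, and summation over dyadic levels gives \eqref{strong}.
\end{proof}

For five variables we need a special case of the G\"otze--Margulis estimate; see Lemma~8.2 of GZ and Buterus et al.\ (2022).

\begin{lemma}\label{GM}
Let $\mathrm{SL}_2(\R)$ act on $\R^2\otimes\R^5$, and let $k_\psi$ be the rotation by the angle $\psi$. For every $g\in\mathrm{SL}_2(\R)$ and every lattice $\Gamma$ of covolume one,
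\[
\int_0^{2\pi}\alpha(gk_\psi\Gamma)^{9/20}\,d\psi\ll\alpha(\Gamma)^{9/20}\|g\|^{1/4}.
\]
\end{lemma}

\begin{lemma}\label{five}
Let $M$ be a $5\times5$ matrix with $\|M\|\ll1$ and $|\det M|\asymp\vt$, whose upper left $4\times4$ corner is regular. If $\rho=T\vt r^2\ge1$, then $f=(\cN_M/r)^{1/2}$ satisfies
\[
\int_{(T)}f\ll\rho^{-c}\log(3R)+T^c .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Fix a large integer $k$. Replace the first and fifth columns $x_1,x_5$ of $M$ by $kx_1+x_5$ and $x_1$, or do the same with the rows, or both, or neither. These unimodular operations change $\cN_M$ by bounded factors. The four resulting corners $M'$ are regular and have a common entry $\mu$ with $|\mu|\gg1$. Fixing the last coordinate of $m$ and taking differences, we see that $f\ll\cN_{M'}^{1/2}\ll R^2$ for each of them.

Suppose that all four corners have $\cH(M',\eta)<h$, where $\eta=\vt/\rho$. If $h\eta$ is not small, then $h\gg\rho$. Otherwise (R) places $M/\mu$ within $O(h\eta)$ of a rational matrix with denominator at most $h^4$. Taking determinants gives $\vt\ll h\eta$ or $\vt+h\eta\gg h^{-20}$. In all cases $h\gg\min\{\rho,\vt^{-1/21}\}$. So \eqref{weak}, applied to a suitable corner, yields
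\begin{equation}\label{f1}
\int_{(T)}\lambda\,\I\{f\ge\lambda\}\ll\lambda^{-c}+\rho^{-c}+\vt^c,\qquad\lambda\ge1 .
\end{equation}

\emph{Step 2.} Equip $\R^{10}$ with the norm $|(m,n)|_t^2=r^{-2}|m|^2+r^2|n-tMm|^2$. We claim that, for some $\delta_0\asymp\min\{1,\vt R\}$,
\begin{equation}\label{supV}
\max_{T\le t\le2T}|V|_t\ge\delta_0\qquad\text{for all rational }V .
\end{equation}
Let $W=V\cap\{n=0\}$, let $W'$ be the projection of $V$ to the $n$-space, and let $j_0,j_1$ be their dimensions. Grade $v$ by the number of factors from the $m$-space. Its lowest nonzero part is an integer vector $v'$ representing $W\oplus W'$. The shear $(m,n)\mapsto(m,n-tMm)$ produces the factor $t^i$ exactly when it lowers the grade by $i$. So each coordinate of the image of $v'$ is one monomial of the corresponding coordinate of the image of $v$. Hence
\[
\max_t|v|_t\gg|v'|_T\ge r^{j_1}\prod_{i\le j_0}\max\{r^{-1},Rs_i\},
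\]
where $s_1\ge s_2\ge\cdots$ are the singular values of $M:W\to\R^5/W'$. If $j=j_0-j_1\le0$, the right side is at least $1$. If $j\ge1$, interlacing gives $s_j\gg\vt$ and $s_i\gg1$ for $i<j$, so the right side is $\gg\vt R$. This proves \eqref{supV}.

Let $\sigma$ be large and $\kappa=\sigma^{1/50}$. Consider the $t\in[T,2T]$ with $\delta_0/2\sigma\le\min_V|V|_t<\delta_0/\sigma$. For each of them choose $V$ minimizing $\kappa^{l(10-l)}|V|_t$, where $l=\dim V$. Then $|V|_t\le\delta_0\sigma^{-1/2}$, and by \eqref{sub} every other $V'$ of dimension $l$ has $|V'|_t\ge\kappa^2|V|_t$. Fix $l$ and one of the $O(\log\sigma)$ dyadic numbers $\nu$ with $\nu\le|V|_t<2\nu$. By \eqref{supV}, Lemma~\ref{cover} applies to the polynomials $|V|_t^2/(\kappa\nu)^2$ with $n=1$ and $\delta=4\kappa^{-2}$. So these $t$ have measure $O(T\sigma^{-c})$.

Summing over dyadic $\sigma\ge\rho^{1/4}$, we find that outside a set of measure $O(T\rho^{-c})$
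\[
f^2\ll\rho^{1/4}/(r\delta_0)\ll\rho^{1/4}(r^{-1}+\rho^{-1})\ll\rho^{-1/4},
\]
because $\rho\le r^2$. Consequently, for a small absolute $c_2>0$,
\begin{equation}\label{f2}
\int_{(T)}f\,\I\{f\le\rho^{c_2}\}\ll\rho^{-c_2}.
\end{equation}

\emph{Step 3.} Repeat the substitution of Lemma~\ref{four} in five variables, with $\mu=|\det M|^{1/5}$. It gives $\cN_M(t)\ll\vt^{-C}\alpha(u+iR^{-2})$, and $\alpha(u_0+i)\ll\vt^{-C}$ for all $u_0$. For $u=u_0+\tan\psi\in[u_0,u_0+1]$, the map $g_{u+iR^{-2}}$ differs from $\operatorname{diag}(R^{-1},R)\,k_{-\psi}\,g_{u_0+i}$ by a bounded left factor in $\mathrm{SL}_2(\R)$. Lemma~\ref{GM} therefore gives $\int_{(T)}\cN_M^{9/20}\ll\vt^{-C}r^{1/4}$.

Combining this with \eqref{f1}, we obtain for $\lambda\ge\rho^{c_2}$
\[
\int_{(T)}f\,\I\{\lambda\le f<2\lambda\}\ll\rho^{-c}+\min\{\vt^c,\vt^{-C}(\lambda/r^2)^{1/10}\}\ll\rho^{-c}+(\lambda/r^2)^{c}.
\]
Sum over dyadic $\lambda\ll R^2$ and add \eqref{f2}.
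\end{proof}

\section{Cancellation in theta sums}

Let $Q$ be a regular symmetric $4\times4$ matrix, let $\ell\in\R^4$, and let $w$ belong to a bounded set of Schwartz functions on $\R^4$. Put
\[
\Xi(t)=r^{-4}\sum_{m\in\Z^4}w(m/r)\,e\bigl(tQ[m]+t\langle\ell,m\rangle\bigr),\qquad H_*=L^{1/c_0}.
\]
In $|\Xi|^2$ fix the difference of the two summation variables and apply Poisson's formula to the remaining one. With \eqref{tails} this gives Weyl's bound
\begin{equation}\label{weyl}
|\Xi(t)|\ll r^{-2}\cN_{2Q}(t)^{1/2}.
\end{equation}

\begin{lemma}\label{theta}
For $1/r\le T_*\le T_1$ we have $\cI_{T_*}(\Xi)\ll ALr^{-2}$, where $A=1+|\ell|/r$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to integer forms.} Let $\eta_0$ be the distance from $Q$ to the set of real multiples of integer matrices of norm at most $H_*$. Let $T_0$ be the point of $[1/r,T_*]$ nearest to $1/(\eta_0r^2)$. If $T_0<T_*$, then $\cH(2Q,1/(Tr^2))\ge\min\{H_*,T/T_0\}$ for $T\ge T_0$. By \eqref{weyl} and \eqref{strong}, the blocks with $T_0\le T\le T_*$ contribute
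\begin{equation}\label{glue}
\ll r^{-2}\sum_T\bigl(1+L(T_0/T)^{c_0}\bigr)\ll Lr^{-2}.
\end{equation}

It remains to bound $\cI_{T_0}(\Xi)$ when $T_0>1/r$, and then $\eta_0\le1/(T_0r^2)<1/r$. Move $Q$ linearly to the symmetric part of its best approximant. The derivative of $\Xi(t)$ along this path is $t\eta_0r^2$ times a sum of the same type. By \eqref{weyl} and \eqref{strong} the total error is $\ll\sum_{T\le T_0}(T/T_0)Lr^{-2}\ll Lr^{-2}$.

So we may assume that $Q=B/H$, where $B$ is a symmetric integer matrix whose entries have no common factor, and $H\asymp\|B\|\ll H_*$. Note that
\begin{equation}\label{height}
\cH(2Q,\eta)\gg H\qquad\text{for }\eta\le1/r .
\end{equation}
Indeed, an approximant $B'$ with $h\le\|B\|$ satisfies $B_{ij}B'_{kl}-B_{kl}B'_{ij}=O(H^3/r)$. These integers vanish, so $B'$ is a nonzero integer multiple of $B$.

\emph{Step 2: Farey arcs.} Put $\tau=t/H$ and $\xi=H\ell$. For $\tau=a/q+\zeta$ with $(a,q)=1$ write $X=1+H|\zeta|r^2$ and $\rho=qX/r$. Poisson's formula gives
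\[
\Xi(t)=\sum_{b\in\Z^4}g(a,b;q)\,\mathcal J\bigl(H\zeta r^2,\ r(\tau\xi-b/q)\bigr),
\]
where
\[
g(a,b;q)=q^{-4}\sum_{m\bmod q}e\Bigl(\frac{aB[m]+\langle b,m\rangle}q\Bigr),\qquad
\mathcal J(s,y)=\int w(x)e(sQ[x]+\langle y,x\rangle)\,dx .
\]
Differencing gives $|g|\le q^{-2}\gamma(q)$, where $\gamma(q)^2$ is the size of the kernel of $2B$ modulo $q$. Moreover,
\begin{equation}\label{J}
|\mathcal J(s,y)|+|\nabla_y\mathcal J(s,y)|\ll(1+|s|)^{-2}\bigl(1+|y|/(1+|s|)\bigr)^{-5}.
\end{equation}
This is clear for $|s|\le1$, and for $|s|>1$ it follows from Parseval's identity and the Fresnel integral. Thus the term with index $b$ is
\begin{equation}\label{term}
\ll q^{-2}\gamma(q)X^{-2}\bigl(1+|a\xi-b+q\zeta\xi|/\rho\bigr)^{-5}.
\end{equation}

Fix a small $\rho_0>0$ and define the major arcs by $\rho\le\rho_0$. They are disjoint, and $\omega_{T_0}$ vanishes on the arc with $a=0$. For any other $\tau$, Dirichlet's theorem gives a fraction with $q\le r$ and $|\zeta|\le1/(qr)$, so that $\rho_0<\rho\le1+H$. Since $\gamma(q)\ll H^2$, \eqref{term} gives
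\[
|\Xi|\ll H^2r^{-2}\rho^{-2}(1+\rho)^4\ll H^4r^{-2}.
\]
By \eqref{weyl}, \eqref{strong} and \eqref{height}, these $\tau$ contribute $\ll r^{-2}(1+H^{-c_0}\log(2+H))\ll r^{-2}$ per block, hence $O(Lr^{-2})$ in all.

Fix $q$ and $\zeta$ with $\rho\le\rho_0$. Let $\Sigma$ be the sum over $a$ of $\Xi(t)e(-tx)\omega_{T_0}(t)/\tau$. Its nonzero terms have $|\tau|\asymp|a|/q$, $1\le|a|\ll T_1r$ and $1/T_1\ll q\le r$. Write $q=q_1q_2$, where $q_2$ is the largest divisor of $q$ coprime to $2\det B$, and put $\sigma(q_2)=\sum_{j\mid q_2}1/j$. We shall prove that
\begin{equation}\label{Sigma}
\Sigma\ll\frac{\gamma(q)}{q}\,X^{-3/2}\Bigl(AL\,(q/r)^{1/4}+\sigma(q_2)\log(2q_1)\Bigr).
\end{equation}

\emph{Step 3: only one line of pairs $(a,b)$ matters.} Put $\delta=(A\rho)^{1/2}$. If $\delta\ge1/100$, then \eqref{Sigma} follows from \eqref{term} and $\sum1/|a|\ll L$. Let $\delta<1/100$ and $\mathcal B=\{(a,b)\in\Z^5:|a\xi-b|\le\delta\}$. Since $|q\zeta\xi|\le A\rho=\delta^2$, the terms outside $\mathcal B$ have total modulus $\ll q^{-1}\gamma(q)X^{-2}\delta L$.

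Let $a_0\ge1$ be the least integer such that $\varepsilon=|a_0\xi-b_0|\le2\delta$ for some $b_0\in\Z^4$. The vector $(a_0,b_0)$ is primitive. We claim that
\begin{equation}\label{bohr}
\sum1/|a|\ll\delta^{1/2}L,\qquad\text{summed over }(a,b)\in\mathcal B\setminus\Z(a_0,b_0),\ 1\le|a|\ll T_1r .
\end{equation}
The first coordinates of the points of $\mathcal B$ are $a_0$-separated and include $0$. This settles the case $a_0\ge\delta^{-1/2}$.

Let $a_0<\delta^{-1/2}$. If two points of $\mathcal B$ differ by $(a,b)\notin\Z(a_0,b_0)$, then
\[
1\le|ab_0-a_0b|\le|a|\varepsilon+2\delta a_0 ,
\]
so $\varepsilon>0$ and $|a|\ge1/(2\varepsilon)$. A coset of $\Z(a_0,b_0)$ contains at most $4\delta/\varepsilon$ points of $\mathcal B$. Thus the terms in \eqref{bohr} have $|a|\ge1/(2\varepsilon)$, and each interval of that length contains $O(\delta/\varepsilon)$ of them. This proves \eqref{bohr}.

Since $\delta^{1/2}=(AXq/r)^{1/4}$, the pairs off the line $\Z(a_0,b_0)$ are covered by the first term of \eqref{Sigma}.

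\emph{Step 4: the sum along the line.} Let $(a,b)=k(a_0,b_0)$, where $(ka_0,q)=1$. Replacing $1/\tau$ by $q/a$ changes it by $O(q/a^2)$, which is admissible in \eqref{Sigma}.

As a function of $k$, $e(-tx)\omega_{T_0}(t)$ is the Fourier transform of a measure of variation $O(1)$. By \eqref{J}, the restriction of $\mathcal J(H\zeta r^2,\cdot)$ to any line, parametrized by arc length, has $L^2$ norm $O(X^{-3/2})$, and so has its derivative. Hence it is the Fourier transform of a measure of variation $O(X^{-3/2})$. It therefore suffices to show that, uniformly in $y$ and $k_0$,
\begin{equation}\label{saw}
\sum_{0<|k|\le k_0,\ (k,q)=1}g(ka_0,kb_0;q)\frac{e(ky)}k\ll q^{-2}\gamma(q)\,\sigma(q_2)\log(2q_1).
\end{equation}

Factor $g$ by the Chinese remainder theorem. The factor modulo $q_1$ has period $q_1$ in $k$ and modulus at most $q_1^{-2}\gamma(q)$. Modulo $q_2$, complete the square and diagonalize $B$. This gives a linear phase in $k$ times four one-dimensional Gauss sums. Each of these depends on $k$ only through the Jacobi symbol $(k/q_2)$, and the four symbols cancel. So this factor is $q_2^{-2}e(ky_0)$ times a constant of modulus one.

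Remove the condition $(k,q_2)=1$ by M\"obius inversion, which costs the factor $\sigma(q_2)$. We are left with symmetric sums $\sum\psi(k)e(ky)/k$, where $|\psi|\le1$ and $\psi$ has period $q_1$. Write $k=j+q_1l$ with $0\le j<q_1$. The terms with $|l|\le1$ and the incomplete periods at the two ends give $O(\log(2q_1))$. For the others $1/k=1/(q_1l)+O(1/(q_1l^2))$. The symmetric partial sums of $\sum e(lq_1y)/l$ are uniformly bounded, so these terms give $O(1)$. This proves \eqref{saw} and \eqref{Sigma}.

\emph{Step 5: summation.} We have $\int X^{-3/2}d\zeta\ll1/(Hr^2)$, $\gamma(q)=\gamma(q_1)$ and $\sum_{n\le x}\sigma(n)\ll x$. Summing \eqref{Sigma} over $1/T_1\ll q\le r$, we bound the contribution of the major arcs by
\[
\ll\frac{AL}{Hr^2}\sum_{q_1}\frac{\gamma(q_1)\log(2q_1)}{q_1}.
\]
The first elementary divisor of $B$ is $1$. Hence $\gamma(q_1)\ll\min\{q_1^{3/2},H^2\}\le q_1^{0.9}H^{0.8}$. The last sum is therefore $\ll H^{0.8}\prod_{p\mid2\det B}(1-p^{-1/20})^{-1}\ll H$, and the lemma follows.
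\end{proof}

\section{From theta sums to sums of random signs}

We now prove Lemma~\ref{signs}. Let $k\in\{4,5\}$, and let $Y_1,Y_2$ be disjoint parts of a sum $Y=\sum\epsilon_jz_j$, each containing $\gg r^2$ vectors of every type $i\le k$. Let $Z'$ be a random $d\times k$ matrix with independent columns, the $i$th being uniform among the vectors of type $i$ in $Y_1$. Define $Z$ from $Y_2$ in the same way.

\begin{lemma}\label{holder}
For all $b$ and $t$,
\[
|\E e(t\Q[Y+b])|\ll r^{-k/2}\,\E\,\cN_M(t)^{1/2},\qquad M=2Z^{\mathsf T}\Q Z'.
\]
This remains true if, given $Z'$, the matrix $Z$ is conditioned on an event of probability at least $1/4$.
\end{lemma}

\begin{proof}
Let $\phi_j(x)=\E e(\langle Y_j,x\rangle)$, and let $\widetilde Y_2$ be the symmetrization of $Y_2$. By the Cauchy--Schwarz inequality, the square of the left side is at most $\E|\phi_1(2t\Q\widetilde Y_2)|$.

For $Z=(z_1,\dots,z_k)$ and a small $\gamma>0$ put
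\[
\psi_Z(x)=\exp\Bigl(-\gamma r^2\sum_{i\le k}\sin^2\pi\langle z_i,x\rangle\Bigr)=\E e(\langle Z\nu,x\rangle).
\]
The coordinates of $\nu$ are independent symmetrized Poisson variables. Shifting the contour in the inversion formula gives $\P\{\nu=m\}\ll r^{-k}e^{-|m|/r}$.

Since $|\cos x|\le\exp(-\frac12\sin^2x)$, we have $|\phi_1|\le\prod_{Z'}\psi_{Z'}^{\P(Z')}$ and $|\phi_2|\le\prod_Z\psi_Z^{\P(Z\mid Z')}$, also under the conditioning. Apply H\"older's inequality, then the identity $\E\psi_{Z'}(2t\Q\widetilde Y_2)=\E|\phi_2(2t\Q Z'\nu)|^2$, and then H\"older's inequality again. This gives
\[
\E|\phi_1(2t\Q\widetilde Y_2)|\le\prod_{Z,Z'}\bigl(\E_\nu\psi_Z(2t\Q Z'\nu)\bigr)^{\P(Z,Z')}.
\]
By \eqref{tails}, the inner expectation is $O(r^{-k}\cN_M(t))$. Take square roots and bound the geometric mean by the arithmetic mean.
\end{proof}

The first $k$ coordinates contribute to $M/2$ a matrix with determinant $\asymp\theta_1\cdots\theta_k$ in modulus and least singular value at least $\theta_k/2$. The other coordinates contribute a matrix of norm at most $\theta_k/20$. Hence $M$ is regular for $k=4$, and it satisfies the assumptions of Lemma~\ref{five} for $k=5$.

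Divide $Y$ into four parts $Y^{(g)}$, each with $\gg r^2$ vectors of each of the first four types. Put $\varkappa(t)=\sum_g\sup_b|\E e(t\Q[Y^{(g)}+b])|$. Lemma~\ref{holder}, \eqref{smallt} and \eqref{strong} give
\begin{equation}\label{kappa}
\varkappa(t)\ll\min\{1,(tr^2)^{-2}\}\quad(|t|\le2/r),\qquad
\int_{(T)}\varkappa\ll Lr^{-2}\quad(1/r\le T\le T_1).
\end{equation}
If $l_1,l_2,l_3$ are affine functions of the signs, then
\begin{equation}\label{split}
|\E\,l_1l_2l_3\,e(t\Q[Y+b])|\ll\varkappa(t)\prod_i(\E\,l_i^2)^{1/2}.
\end{equation}
Indeed, split each $l_i$ according to the four parts. Each resulting product is independent of one part. Condition on the other parts and use Khinchin's inequality.

\begin{proof}[Proof of Lemma \ref{signs}]
\emph{Step 1: reduction to $d=4$.} By \eqref{split}, $|\nabla_b^3\varphi_b(t)|\ll A_b^3(t^2r+|t|^3r^3)\varkappa(t)$. With \eqref{kappa} this proves the second bound.

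If $T_1<1$, then $d\ge5$ and $T\vt r^2\ge T/T_1$. Lemmas~\ref{holder} and~\ref{five} give
\begin{equation}\label{high}
\int_{T_1\le|t|\le2}|\varphi_b|\frac{dt}{|t|}\ll r^{-2}\sum_{T_1\le T\le1}\bigl((T_1/T)^c\log(3Tr)+T^c\bigr)\ll Lr^{-2}.
\end{equation}
The first bound follows from \eqref{kappa} and \eqref{high}. For the third it remains to estimate $\cI_{T_1}(\varphi_b)$.

We may assume that $T_1>1/r$, so that $\vt r^2\le1/T_1$. Shrink the diagonal entries of $\Q$ after the fourth linearly to zero. The bounds \eqref{kappa} and \eqref{split} hold along this path. The derivative of $\varphi_b(t)$ is $O(A_b^2\varkappa(t)|t|/T_1)$, so the total error is $O(A_b^2Lr^{-2})$. Project onto $\R^4$ and absorb the summands of type $5$ into $b$. It now suffices to prove that $\cI_{T_1}(\varphi_b)\ll A_bLr^{-2}$ for $d=4$.

\emph{Step 2: scales without lattice structure.} Let $\mathcal D\subset\R^4$ be the set of rational vectors with a common denominator at most $H_*^2$. An \emph{$\eta$-model} is a matrix $P$, with $\|P\|+\|P^{-1}\|$ below a large fixed constant, such that for each type at least $r^2/5$ of the $z_j$ lie within $\eta$ of $P\mathcal D$. Let $\eta_0$ be the infimum of the $\eta$ for which a model exists. Let $T_0$ be the point of $[1/r,T_1]$ nearest to $1/(\eta_0r^2)$.

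Suppose that $T_0<T_1$, and let $T_0\le T\le T_1$. Put $\eta=1/(Tr^2)$ and $h=\min\{H_*,\gamma T/T_0\}$, with $\gamma>0$ small. Let $Y_1$ and $Y_2$ each take half of the vectors of every type. We claim that, for each value of $Z'$,
\[
\P\{\cH(M,\eta)\ge h\mid Z'\}\ge1/4 .
\]

Suppose not, and write $M^{\mathsf T}=FZ$, where $F=2Z'^{\mathsf T}\Q$ is fixed and regular. By Fubini's theorem there is a vector $z^*$ of type $1$ with the following property. With probability at least $1/2$, we have $\cH(\cdot,\eta)<h$ both for $FZ$ and for the matrix obtained from it by replacing the first column by $Fz^*$. Let $\mu$ be an entry of $Fz^*$ of largest modulus. The two matrices share their second column. Applying (R) to each of them shows that $FZ/\mu$ is within $O(h\eta)$ of a rational matrix with denominator at most $h^2$. So $\mu F^{-1}$ is an $O(h\eta)$-model. Since $h\eta\le\gamma\eta_0$, this is impossible for small $\gamma$.

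The claim, Lemma~\ref{holder} and \eqref{strong} give $\int_{(T)}|\varphi_b|\ll r^{-2}(1+Lh^{-c_0})$. These bounds sum to $O(Lr^{-2})$, as in \eqref{glue}. It remains to estimate $\cI_{T_0}(\varphi_b)$ when $T_0>1/r$.

\emph{Step 3: passing to the model.} There is now a model with $\eta=2/(T_0r^2)<2/r$. The set $P\mathcal D$ has $O(L^C)$ points of norm at most $2$. So we can keep at least $r^2/10$ vectors $z_j$ of each type, with approximants $z_j^0\in P\mathcal D$, in such a way that each approximant occurs $\gg r^2L^{-C}$ times. Condition on the other signs. This increases $A_b$ by $O(1)$ on average.

Move the kept vectors linearly from $z_j$ to $z_j^0$. They stay within $1/5$ of the basis vectors, so the matrices $M$ remain regular and \eqref{kappa} remains valid. By \eqref{split}, the derivative of $\varphi_b(t)$ is $O(A_b\varkappa(t)|t|/T_0)$. The total error is $O(A_bLr^{-2})$. We may thus assume that $Y=\sum\epsilon_jz_j^0$.

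\emph{Step 4: a local limit theorem.} Let $\Gamma$ be the lattice generated by the $z_j^0$. Let $\Gamma_0=Z_0\Z^4$, where the columns of $Z_0$ are four approximants, one for each type. In this basis each $z_j^0$ has denominator $O(L^C)$, so $\log[\Gamma:\Gamma_0]\ll L^C$. The sum $Y$ takes values in a coset $y_0+\Gamma$, and
\[
\phi(x):=\E e(\langle Y,x\rangle)=\prod_j\cos\pi\langle z_j^0,x\rangle .
\]

Suppose that all $\langle z_j^0,x\rangle$ are within $\delta$ of integers. Then $x$ is within $O(\delta)$ of a point $x_0$ of the dual lattice $\Gamma_0^*$. The numbers $\langle z_j^0,x_0\rangle$ have denominators $O(L^C)$. If $\delta$ is a small multiple of $L^{-C}$, they must be integers, that is, $x_0\in\Gamma^*$. Each approximant occurs $\gg r^2L^{-C}$ times, and $L\le\log3r$. Hence $|\phi(x)|\le e^{-r}$ whenever $\operatorname{dist}(x,\Gamma^*)\ge1/8$.

Nonzero vectors of $\Gamma^*$ are longer than $1/2$. Define $w$ by $\widehat w(rx)=\phi(x)\chi(8|x|)$. Fourier inversion on $\R^4/\Gamma^*$ gives
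\[
\P\{Y=y\}=\det(\Gamma)\,r^{-4}w(y/r)+O(e^{-r}),\qquad y\in y_0+\Gamma .
\]
For $|x|\le r/4$ we have $-\log\phi(x/r)\asymp|x|^2$, and each derivative of this function is $O(1+|x|)$. So $w$ belongs to a bounded set of Schwartz functions. Sum the error over $|y|\le3r^2$, a ball containing the support of $Y$, and use the decay of $w$ outside it. This shows that the approximation holds in total variation with error $O(r^{-3})$.

Finally, split $y_0+\Gamma$ into cosets $y_1+\Gamma_0$ with $|y_1|\ll1$. Up to $O(r^{-3})$, the function $\varphi_b(t)$ is the average over these cosets of
\[
|\det Z_0|\,r^{-4}\sum_{m\in\Z^4}w\Bigl(\frac{y_1+Z_0m}r\Bigr)\,e\bigl(t\Q[Z_0m+y_1+b]\bigr).
\]
Lemma~\ref{theta}, with $Q=Z_0^{\mathsf T}\Q Z_0$ and $\ell=2Z_0^{\mathsf T}\Q(y_1+b)$, gives $\cI_{T_0}(\varphi_b)\ll A_bLr^{-2}$. This completes the proof of Lemma~\ref{signs}, and with it that of Theorem~\ref{main}.
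\end{proof}

\end{document}
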